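\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\renewcommand{\Re}{\operatorname{Re}}

\title[Weighted Hilbert transforms via spectral curves]{Complete boundedness of weighted Hilbert transforms via spectral curves}
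\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every spectral curve over the disc, of any degree and genus, is a limit of positive combinations of trivial ones. Precisely, a homogeneous integral inequality that holds for the boundary values of all holomorphic functions also holds for the sum over the sheets of every spectral curve. The reduction is a random deformation of the curve whose covariance is given by a kernel of Bergman type. As the main application, we prove that for $1<p<\infty$ every singular integral operator $c+aHb$ with real bounded coefficients has the same norm on $L^p(\R;S_p)$ as on $L^p(\R)$. Here $H$ is the Hilbert transform and $S_p$ is the Schatten class. In particular, every two-weight inequality for the Hilbert transform holds for matrix-valued functions of any size, with the same constant.
\end{abstract}

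\maketitle
\tableofcontents

\section{Introduction}

A spectral curve is a Riemann surface with two functions $x$ and $y$. The simplest ones are the \emph{trivial} curves, on which $x$ is a global coordinate, so that the curve is a graph $y=G(x)$. Many closed formulas in topological recursion~\cite{EO} come from a reduction to this case. In particular, Alexandrov, Bychkov, Dunin-Barkowski, Kazarian, and Shadrin~\cite{ABDKS} connect the spectral curves of weighted Hurwitz numbers to trivial ones by $x-y$ swaps and shifts $x\mapsto x+\psi(y)$. These dualities do not change the Riemann surface, so they never turn a curve of positive genus into a graph. One may ask for a reduction that applies to all curves.

We construct such a reduction for spectral curves over the disc. It deforms the curve at random, and it recovers the original curve as an average. We say at once that it concerns the curve itself, that is, the form $\omega^{(0)}_1=y\,dx$. We prove nothing about the higher differentials of topological recursion. The strength of the reduction is that it preserves inequalities, and our main application is in noncommutative harmonic analysis.

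\subsection{Perspective and results}

Let $1<p<\infty$ and let $T$ be a bounded operator on $L^p(\R)$. Applied entrywise, $T$ acts on matrix-valued functions, which we measure in the Schatten norm. The supremum of the resulting operator norms over all matrix sizes is the \emph{completely bounded norm} of $T$. For $p\ne2$ it can be infinite, even for Fourier multipliers~\cite{Pisier}. The following is known about the Hilbert transform
\begin{equation}
Hf(t)=\frac1\pi\,\mathrm{p.v.}\!\int_\R\frac{f(s)}{t-s}\,ds .
\end{equation}
\begin{description}
\item[No weights] The scalar norm is $\cot(\pi/2p^*)$, where $p^*=\max(p,p/(p-1))$, see~\cite{Pichorides}. The completely bounded norm is finite~\cite{GK,Bourgain}, and the problem of finding it goes back to Gohberg and Krein. Neuwirth and Ricard~\cite{NR} showed that the two norms agree for even integers $p$. Long~\cite{Long} recently proved this for all $p$, along with related sharp inequalities.
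\item[Two weights] In the scalar case, the pairs of weights for which $H$ maps $L^2(v)$ to $L^2(w)$ are described in~\cite{CS,LSSU,Lacey}. General pairs are out of reach of the classical Calder\'on--Zygmund theory, which is the usual source of vector-valued estimates.
\item[Two matrices] Hein\"avaara~\cite{Heinavaara} proved that every real plane in $S_p$ is isometric to a subspace of $L^p$. Thus an $L^p$ inequality between real linear combinations of two functions remains true for two matrices. For three matrices this is false in general.
\end{description}

Our main result (Theorem~\ref{thm:main}) is the equality
\begin{equation}
\|c+aHb\|_{L^p(\R;S_p)\to L^p(\R;S_p)}=\|c+aHb\|_{L^p(\R)\to L^p(\R)}
\end{equation}
for all real $a,b,c\in L^\infty(\R)$. It implies that for \emph{arbitrary} weights $v$ and $w$ the scalar inequality
\begin{equation}\label{eq:two-weight-scalar}
\int_\R|Hg|^p\,w\,dt\le C^p\int_\R|g|^p\,v\,dt
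\end{equation}
extends to $S_p$-valued functions with the same $C$ (Corollary~\ref{cor:two-weight}). The case $v=w=1$ is Long's theorem. For general weights and $p\ne2$ we do not know of a published proof that the matrix inequality holds with any constant independent of the size of the matrices.

Spectral curves enter as follows. For a Hermitian $g$ the function $F=g+iHg$ is holomorphic. Using Hein\"avaara's theorem, one bounds the difference between the two sides of the matrix inequality from below by an integral of $\sum_i u(x,y_i(x))$. Here $y_i(x)$ are the eigenvalues of $F(x)$, and $u$ is subharmonic in $y$. Without weights, $u$ does not depend on $x$, and the mean value inequality finishes the proof. With weights, all we know about $u$ is that its integral is nonnegative along the graph of each holomorphic function. The eigenvalues, however, form a multivalued function, whose graph $\det(y-F(x))=0$ can have any genus.

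Theorem~\ref{thm:reduction} closes this gap, and it is the central new step of the paper. It says that, for an integrand homogeneous in $y$, nonnegativity on trivial curves implies nonnegativity on all curves. Its closest relatives known to us are the theorems of Alexander--Wermer, Forstneri\v{c}, and S\l odkowski~\cite{AW,Forstneric,Slodkowski}, which fill certain polynomial hulls fibered over the circle by graphs. Those theorems concern pointwise constraints rather than integral ones, and our method is different.

\subsection{Organization of the paper}
Section~\ref{sec:curves} introduces spectral curves over the disc and represents them by Lax matrices that are normal on the boundary. Section~\ref{sec:reduction} contains the reduction to trivial curves. In Section~\ref{sec:transfer} we pass from eigenvalues to Schatten norms. The main theorem is proved in Section~\ref{sec:Hilbert}, and Section~\ref{sec:examples} gives two more examples.

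\subsection{Notation}
\begin{itemize}
\item $\D$ is the open unit disc, $\T$ is its boundary, and $m$ is the normalized arc length on $\T$.
\item $\cA$ is the algebra of functions holomorphic in $\D$ and continuous on $\overline\D$. Polynomials are uniformly dense in it.
\item $\cM_N$ is the affine space of monic complex polynomials of degree $N$ in $y$. For a polynomial $Q$ we denote by $|Q|$ the Euclidean norm of its vector of coefficients, so $|Q|\ge1$ on $\cM_N$.
\item For a matrix $Z$ we put $\Re Z=(Z+Z^*)/2$ and $\|Z\|_p^p=\tr(Z^*Z)^{p/2}$. The operator norm is $\|Z\|$, and $\adj Z$ is the adjugate matrix.
\item A function $u$ on $\C$ is \emph{$p$-homogeneous} if $u(ty)=t^pu(y)$ for all $t>0$. No rotational symmetry is assumed.
\end{itemize}

\section{Spectral curves over the disc}\label{sec:curves}

\subsection{Generic curves}

\begin{definition}
A \emph{spectral curve of degree $N$} is given by a polynomial
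\begin{equation}
P(x,y)=y^N-e_1(x)y^{N-1}+\dots+(-1)^Ne_N(x),\qquad e_j\in\cA .
\end{equation}
We write $P_x=P(x,\cdot)\in\cM_N$. Its roots $y_1(x),\dots,y_N(x)$, listed with multiplicities in any order, are the \emph{sheets} over $x$. A curve of degree one is called \emph{trivial}. Convergence of curves means uniform convergence of the coefficients $e_j$.
\end{definition}

\begin{definition}
A polynomial $Q\in\cM_N$ is \emph{separated} if its roots are nonzero and have pairwise distinct arguments. A spectral curve $P$ is \emph{generic} if $P_x$ has simple roots for every $x\in\T$ and is separated for almost every $x\in\T$.
\end{definition}

\begin{lemma}\label{lem:generic}
Generic curves are dense among the spectral curves of degree $N$.
\end{lemma}

\begin{proof}
We may assume that the $e_j$ are polynomials. For each $x$ there are at most $N-1$ values $\varepsilon\in\C$ for which $P_x+\varepsilon$ has a multiple root. Hence the set of such pairs $(x,\varepsilon)\in\T\times\C$ is semialgebraic of real dimension at most one, and its projection to $\C$ has empty interior. After adding a small constant to $P$, we may therefore assume that $P_x$ has simple roots for all $x\in\T$.

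For a fixed $x\in\T$, the polynomial $P(x,y+\delta)$ is separated unless $\delta$ is a root of $P_x$ or lies on a real line through two roots. These $\delta$ form a null set. By Fubini's theorem, $P(x,y+\delta)$ is generic for almost every $\delta\in\C$.
\end{proof}

\subsection{Normal Lax matrices}

We use the classical spectral factorization theorem~\cite{WM,CG}. It states that a smooth function $W$ on $\T$ with values in positive definite matrices can be written as $W=S^*S$, where the entries of $S$ and of $S^{-1}$ belong to $\cA$.

\begin{lemma}\label{lem:Lax}
For a generic curve $P$ there is an $N\times N$ matrix $L$ with entries in $\cA$ such that $P(x,y)=\det(y-L(x))$ and $L(x)$ is normal for every $x\in\T$.
\end{lemma}

\begin{proof}
Let $K(x)$ be the companion matrix of $P_x$. For $x\in\T$ its spectrum is simple. Let $E_1,\dots,E_N$ be its spectral idempotents. The matrix $W=\sum_iE_i^*E_i$ is positive definite and does not depend on their numbering, so it is a smooth function on $\T$. Write $W=S^*S$ as above and put $L=SKS^{-1}$.

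Since $E_jE_i=\delta_{ij}E_i$, we have $WE_i=E_i^*E_i=E_i^*W$. This means that the spectral idempotents $\Pi_i=SE_iS^{-1}$ of $L$ are Hermitian. Thus $L$ is normal on $\T$.
\end{proof}

\subsection{A Gaussian deformation}

For $Q=\prod_j(y-y_j)\in\cM_N$ put
\begin{equation}
\sigma_i(Q)=y_i\,\frac{\partial Q}{\partial y_i}=-y_i\prod_{j\ne i}(y-y_j),\qquad i=1,\dots,N.
\end{equation}
This is the variation of $Q$ under a dilation of its $i$-th root. Each coefficient of $\sigma_i(Q)$ is, up to sign, a sum of products of roots with distinct indices. Landau's inequality $\prod_j\max(1,|y_j|)\le|Q|$ therefore gives
\begin{equation}\label{eq:linear-growth}
|\sigma_i(Q)|\le C_N|Q| .
\end{equation}
In the same way, for positive numbers $\xi_1,\dots,\xi_N$,
\begin{equation}\label{eq:dilated-growth}
\Bigl|\prod_i(y-\xi_iy_i)\Bigr|\le C_N|Q|\prod_i(1+\xi_i).
\end{equation}

One cannot dilate the sheets of a curve separately, because the monodromy permutes them. The next proposition shows that this is nevertheless possible in distribution, to first order.

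\begin{proposition}\label{prop:Gaussian}
Let $P$ be a generic curve. There is a Gaussian random vector $V$ in a finite-dimensional space of polynomials in $y$ of degree less than $N$, with coefficients in $\cA$, that has the following property. For every $x\in\T$ the polynomial $V_x$ is distributed as $\sum_i\eta_i\sigma_i(P_x)$, where $\eta_1,\dots,\eta_N$ are independent real standard Gaussian variables.
\end{proposition}

\begin{proof}
Take $L$ from Lemma~\ref{lem:Lax}. Let $M$ be a random Hermitian matrix with density proportional to $e^{-\tr M^2/2}$, and put
\begin{equation}
V(x,y)=-\tr\bigl(M\,L(x)\adj(y-L(x))\bigr).
\end{equation}
The coefficients of $V$ lie in $\cA$ and depend linearly on $M$. For $x\in\T$ we have
\[
L\adj(y-L)=\sum_iy_i\,\Pi_i\prod_{j\ne i}(y-y_j),
\]
so $V_x=\sum_i\tr(M\Pi_i)\,\sigma_i(P_x)$. The $\Pi_i$ are mutually orthogonal Hermitian projections of rank one. They are orthonormal in the Euclidean space of Hermitian matrices. Hence the numbers $\tr(M\Pi_i)$ are independent real standard Gaussian variables.
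\end{proof}

\begin{remark}
The last step is the observation behind Dyson's Brownian motion~\cite{Dyson}. It also has a meaning in the language of topological recursion. If the curve is smooth, then $\Pi\,dx=\adj(y-L)\,dx/\partial_yP$ is a holomorphic matrix-valued $1$-form on it, and
\[
B(z_1,z_2)=\tr\bigl(\Pi(z_1)\Pi(z_2)\bigr)\frac{dx_1\,dx_2}{(x_1-x_2)^2}
\]
is a symmetric bi-differential whose only pole is on the diagonal, with bi-residue $1$. This kernel is familiar from determinantal formulas~\cite{BE}. Our deformation varies $y\,dx$ by $y\,\eta$, where $\eta=\tr(M\Pi)\,dx$ is a Gaussian $1$-form with covariance $(x_1-x_2)^2B$. We do not use this description below.
\end{remark}

\section{Reduction to trivial spectral curves}\label{sec:reduction}

\subsection{The statement}

In this section and the next one, $0<p<\infty$.

\begin{definition}
A \emph{$p$-integrand} is a function $\Psi\colon\T\times\C\to\R$ that is measurable in $x$, continuous and $p$-homogeneous in $y$, and satisfies $|\Psi(x,y)|\le C|y|^p$ for some constant $C$. It is \emph{valid} if
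\begin{equation}
\int_\T\Psi(x,G(x))\,dm(x)\ge0\qquad\text{for all }G\in\cA .
\end{equation}
By dominated convergence, it is enough to check this for polynomials $G$.
\end{definition}

\begin{theorem}\label{thm:reduction}
Let $\Psi$ be a valid $p$-integrand. Then for every spectral curve, of any degree $N$,
\begin{equation}
\int_\T\sum_{i=1}^N\Psi(x,y_i(x))\,dm(x)\ge0 .
\end{equation}
\end{theorem}

The following dual form explains in what sense a curve is an average of trivial ones.

\begin{corollary}
Let $P$ be a spectral curve, and let $\chi_1,\dots,\chi_r$ be continuous $p$-homogeneous real functions on $\C$. For every $\varepsilon>0$ there are polynomials $G_1,\dots,G_n$ such that
\[
\int_\T\Bigl|\sum_{i=1}^N\chi_l(y_i(x))-\sum_{k=1}^n\chi_l(G_k(x))\Bigr|\,dm(x)<\varepsilon,\qquad l=1,\dots,r .
\]
\end{corollary}

\begin{proof}
By homogeneity, the vectors $\bigl(\sum_k\chi_l(G_k)\bigr)_{l=1}^r$ form a convex cone in $L^1(\T;\R^r)$. A functional $(\nu_l)\in L^\infty(\T;\R^r)$ is nonnegative on this cone exactly when $\sum_l\nu_l(x)\chi_l(y)$ is valid. Apply Theorem~\ref{thm:reduction} and the Hahn--Banach theorem.
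\end{proof}

\begin{example}
For the Airy curve $y^2=x$ the average can be written down. Put $G_\theta(x)=e^{i\theta}+e^{-i\theta}x$. At $x=e^{i\phi}$ we have $G_\theta=2e^{i\phi/2}\cos(\theta-\phi/2)$. Therefore
\[
\int_0^{2\pi}\Psi(x,G_\theta(x))\,d\theta=\kappa_p\bigl(\Psi(x,\sqrt x)+\Psi(x,-\sqrt x)\bigr)
\]
with a constant $\kappa_p>0$.

The same curve shows that homogeneity cannot be dropped. The number $\delta=\inf_{G\in\cA}\int_\T|G^2-x|\,dm$ is positive. Otherwise a sequence of squares would converge to $x$ locally uniformly in $\D$, and by Hurwitz's theorem some of them would have a simple zero. The integral of $|y^2-x|-\delta$ is thus nonnegative on all trivial curves and negative on the Airy curve.
\end{example}

The plan of the proof is as follows. We iterate Proposition~\ref{prop:Gaussian} to deform the curve so that its sheets over each boundary point are multiplied by independent geometric Brownian motions. The sum of the sheets is a single-valued holomorphic function at all times. After a long time, one sheet dominates this sum.

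\subsection{One step}

Fix $N$. A \emph{test function} is a function $g\colon\T\times\cM_N\to\R$ that is measurable in $x$, continuous in $Q$, and satisfies $|g(x,Q)|\le C|Q|^r$ for some $C$ and $r$. For a curve $P$ of degree $N$ put
\begin{equation}
\langle g,P\rangle=\int_\T g(x,P_x)\,dm(x).
\end{equation}
Let $\mathcal K$ be the set of test functions $g$ with $\langle g,P\rangle\ge0$ for all such $P$. The pairing is continuous in $P$ by dominated convergence. So, by Lemma~\ref{lem:generic}, membership in $\mathcal K$ can be checked on generic curves.

For $h>0$ define
\begin{equation}
(\mathsf P_hg)(x,Q)=\E\,g\Bigl(x,\;Q+\sqrt h\sum_{i=1}^N\eta_i\sigma_i(Q)\Bigr),
\end{equation}
where the $\eta_i$ are independent real standard Gaussian variables. This expression does not depend on the numbering of the roots of $Q$. By the continuity of roots and~\eqref{eq:linear-growth}, it is again a test function.

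\begin{lemma}\label{lem:step}
If $g\in\mathcal K$, then $\mathsf P_hg\in\mathcal K$.
\end{lemma}

\begin{proof}
Let $P$ be generic and take $V$ from Proposition~\ref{prop:Gaussian}. Every realization of $P+\sqrt h\,V$ is a spectral curve of degree $N$. By Fubini's theorem,
\[
\langle\mathsf P_hg,P\rangle=\E\,\langle g,P+\sqrt h\,V\rangle\ge0 .\qedhere
\]
\end{proof}

\subsection{The diffusion limit}

Let $W_1,\dots,W_N$ be independent real Brownian motions starting at $0$, and let $\xi_i(t)=e^{W_i(t)-t/2}$. For $Q=\prod_i(y-y_i)$ put
\begin{equation}
Q(t)=\prod_{i=1}^N\bigl(y-\xi_i(t)y_i\bigr),\qquad(\mathsf T_tg)(x,Q)=\E\,g(x,Q(t)).
\end{equation}
By~\eqref{eq:dilated-growth}, $\mathsf T_tg$ is a test function.

\begin{lemma}\label{lem:Euler}
Let $g$ be a test function and let $t>0$.
\begin{enumerate}
\item There are constants $C$ and $r$ such that $|(\mathsf P_{t/n}^ng)(x,Q)|\le C|Q|^r$ for all $x$, $Q$, and $n\ge t$.
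\item If $Q$ is separated, then $(\mathsf P_{t/n}^ng)(x,Q)\to(\mathsf T_tg)(x,Q)$ as $n\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $h=t/n$. Choose a Borel numbering of the roots on $\cM_N$, and define
\begin{equation}\label{eq:Euler}
Q_0=Q,\qquad Q_{k+1}=Q_k+\sum_i\sigma_i(Q_k)\bigl(W_i((k+1)h)-W_i(kh)\bigr).
\end{equation}
For any choice of the numbering, $(\mathsf P_h^ng)(x,Q)=\E\,g(x,Q_n)$.

Given $Q_k$, the increment in~\eqref{eq:Euler} is a centered Gaussian vector. Let $l$ be a positive integer and expand $|Q_{k+1}|^{2l}$ in powers of this increment. The linear term has mean zero, so~\eqref{eq:linear-growth} gives $\E|Q_{k+1}|^{2l}\le(1+C_{N,l}h)\,\E|Q_k|^{2l}$ for $h\le1$. Consequently,
\begin{equation}\label{eq:moments}
\E|Q_n|^{2l}\le e^{C_{N,l}t}|Q|^{2l}.
\end{equation}
This proves (1).

Now let $Q$ be separated. Choose disjoint open sectors $U_1,\dots,U_N$ with vertex $0$ such that $y_i\in U_i$. Let $\Omega\subset\cM_N$ be the open set of polynomials with one root in each sector. On $\Omega$ we number the roots by the sectors. Then the $\sigma_i$ are holomorphic vector fields on $\Omega$.

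Each root of $Q(s)$ moves along its own ray, so $Q(s)$ stays in $\Omega$ for all $s$. We have $d\xi_i=\xi_i\,dW_i$, and $Q(s)$ is affine in each $\xi_i$ separately. Hence It\^o's formula has no second order term, and
\begin{equation}\label{eq:SDE}
dQ(s)=\sum_i\sigma_i(Q(s))\,dW_i(s).
\end{equation}
Thus~\eqref{eq:Euler} is the Euler scheme for~\eqref{eq:SDE}.

Fix $\varepsilon>0$. Choose a compact set $K\subset\Omega$ that contains $Q(s)$ for all $s\le t$ with probability at least $1-\varepsilon$. Choose $\rho>0$ and smooth compactly supported vector fields $\tilde\sigma_i$ that coincide with $\sigma_i$ on the $\rho$-neighborhood of $K$. Let $\tilde Q(s)$ and $\tilde Q_k$ be the solution and the Euler scheme for these fields, both starting at $Q$. For globally Lipschitz coefficients the Euler scheme converges strongly~\cite[Section~10.2]{KP}; in particular, $\max_{k\le n}|\tilde Q_k-\tilde Q(kh)|\to0$ in probability.

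On the event that $Q(s)$ stays in $K$, we have $\tilde Q(s)=Q(s)$ for $s\le t$ by pathwise uniqueness. If, in addition, the above maximum is less than $\rho$, then $\tilde Q_k=Q_k$ for all $k\le n$, by induction on $k$. Since $\varepsilon$ is arbitrary, $Q_n\to Q(t)$ in probability. The variables $g(x,Q_n)$ are uniformly integrable by~\eqref{eq:moments}, and (2) follows.
\end{proof}

\begin{proposition}\label{prop:semigroup}
If $g\in\mathcal K$, then $\mathsf T_tg\in\mathcal K$ for all $t>0$.
\end{proposition}

\begin{proof}
Let $P$ be generic. By Lemma~\ref{lem:step}, $\langle\mathsf P^n_{t/n}g,P\rangle\ge0$ for all $n$. The polynomial $P_x$ is separated for almost every $x$. By Lemma~\ref{lem:Euler} and dominated convergence, these numbers tend to $\langle\mathsf T_tg,P\rangle$.
\end{proof}

\subsection{The long time limit}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Put $g(x,Q)=\Psi(x,y_1+\dots+y_N)$, where the $y_i$ are the roots of $Q$. The sum of the sheets of a spectral curve is the function $e_1\in\cA$. Since $\Psi$ is valid, $g\in\mathcal K$. By Proposition~\ref{prop:semigroup}, for every curve and every $t>0$,
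\begin{equation}\label{eq:finite-time}
\int_\T\E\,\Psi\Bigl(x,\sum_i\xi_i(t)\,y_i(x)\Bigr)dm(x)\ge0 .
\end{equation}

Put $c_t=\E\,\xi_1(t)^p$. Let $\E_k$ denote the expectation for the probability measure with density $\xi_k(t)^p/c_t$. Under this measure the variables $W_i(t)$ remain independent, and the mean of $W_k(t)$ is shifted by $pt$. So for $i\ne k$ the variable $\log(\xi_i/\xi_k)$ is Gaussian with mean $-pt$ and variance $2t$. It follows that $\xi_i/\xi_k\to0$ in distribution as $t\to\infty$.

We split the expectation in~\eqref{eq:finite-time} according to which $\xi_k$ is the largest, and use homogeneity:
\begin{equation}
\frac1{c_t}\,\E\,\Psi\Bigl(x,\sum_i\xi_iy_i\Bigr)
=\sum_{k=1}^N\E_k\Bigl[\mathbf 1_{\{\xi_k=\max_i\xi_i\}}\,\Psi\Bigl(x,\;y_k+\sum_{i\ne k}\frac{\xi_i}{\xi_k}\,y_i\Bigr)\Bigr].
\end{equation}
The expression in square brackets is bounded by $C(\sum_i|y_i|)^p$. Hence the right hand side tends to $\sum_k\Psi(x,y_k)$, and it is bounded uniformly in $t$ and $x$ when $y_i=y_i(x)$. It remains to divide~\eqref{eq:finite-time} by $c_t$ and let $t\to\infty$.
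\end{proof}

\section{From eigenvalues to Schatten norms}\label{sec:transfer}

\subsection{Review of tracial joint spectral measures}

We identify $\R^2$ with $\C$, and a pair of Hermitian matrices $A,B$ with the matrix $Z=A+iB$. In this notation the main theorem of~\cite{Heinavaara} reads as follows.

\begin{theorem}[Hein\"avaara]\label{thm:Heinavaara}
For every square matrix $Z$ there is a positive measure $\mu_Z$ on $\C\setminus\{0\}$ such that
\begin{equation}\label{eq:Heinavaara}
\int\varphi\bigl(\Re(\gamma y)\bigr)\,d\mu_Z(y)=\int_0^1\tr\varphi\bigl(t\Re(\gamma Z)\bigr)\,\frac{1-t}t\,dt
\end{equation}
for all $\gamma\in\C$ and all measurable $\varphi\colon\R\to\R$ such that $\varphi(0)=0$ and $\varphi(s)/s$ is locally integrable.
\end{theorem}

The choice $\varphi(s)=|s|^p$ gives
\begin{equation}\label{eq:pencil}
\|\Re(\gamma Z)\|_p^p=p(p+1)\int|\Re(\gamma y)|^p\,d\mu_Z(y).
\end{equation}
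In particular, $|y|^q$ is $\mu_Z$-integrable for every $q>0$. Taking $|\gamma|=1$ and the indicator function of $\{|s|>\|Z\|\}$ as $\varphi$, we see that $\mu_Z$ is supported in the disc $|y|\le\|Z\|$.

The next lemma compares $\mu_Z$ with the spectrum of $Z$. Sharp inequalities with spectral correction terms appear in~\cite{Long}, and we claim no novelty for this step. We derive the version we need from Jensen's formula.

\begin{lemma}\label{lem:Jensen}
Let $u\colon\C\to\R$ be continuous, subharmonic, and $p$-homogeneous. If $Z$ has eigenvalues $y_1,\dots,y_N$, then
\begin{equation}
p(p+1)\int u\,d\mu_Z\ge\sum_{i=1}^Nu(y_i).
\end{equation}
\end{lemma}

\begin{proof}
For a square matrix $Y$ and $\zeta\in\C$ put
\begin{align*}
J_Y(\zeta)&=\int_\T\log\bigl|\det\bigl(2\Re(\gamma(Y-\zeta))\bigr)\bigr|\,dm(\gamma)\\
&=\int_\T\log\bigl|\det\bigl((Y-\zeta)+w(Y-\zeta)^*\bigr)\bigr|\,dm(w).
\end{align*}
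By Jensen's formula in the variable $w$,
\begin{equation}\label{eq:Mahler}
J_Y(\zeta)\ge\log|\det(Y-\zeta)| ,
\end{equation}
with equality if the determinant has no zeros in $|w|<1$. At such a zero, a unit vector $v$ in the kernel gives a number $\tau=\langle(Y-\zeta)v,v\rangle$ with $\tau+w\bar\tau=0$. Then $\tau=0$ and $\zeta=\langle Yv,v\rangle$. Hence~\eqref{eq:Mahler} is an equality for $|\zeta|>\|Y\|$. For matrices of size one it is always an equality.

Let $\chi$ be a smooth compactly supported real function on $\C$ with $\Delta\chi\ge0$ on the disc $|\zeta|\le\|Z\|$. For $\gamma\in\T$ and $s\in\R$ put
\[
\varphi_\gamma(s)=\frac1{2\pi}\int_\C\log\bigl|2s-2\Re(\gamma\zeta)\bigr|\,\Delta\chi(\zeta)\,d^2\zeta .
\]
The substitution $\zeta\mapsto\bar\gamma(\zeta+s)$ shows that this function is smooth in $(\gamma,s)$. By Fubini's theorem,
\[
\int_\T\tr\varphi_\gamma\bigl(\Re(\gamma Y)\bigr)\,dm(\gamma)=\frac1{2\pi}\int_\C J_Y(\zeta)\,\Delta\chi(\zeta)\,d^2\zeta .
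\]
Recall that $\frac1{2\pi}\int\log|y-\zeta|\,\Delta\chi(\zeta)\,d^2\zeta=\chi(y)$. We apply~\eqref{eq:Mahler} and its equality cases to a number $Y=y$ and to $Y=tZ$ with $0\le t\le1$. This gives
\[
\int_\T\varphi_\gamma\bigl(\Re(\gamma y)\bigr)\,dm(\gamma)=\chi(y),\qquad
\int_\T\tr\varphi_\gamma\bigl(t\Re(\gamma Z)\bigr)\,dm(\gamma)\ge\sum_i\chi(ty_i).
\]
Now use~\eqref{eq:Heinavaara} for $\varphi_\gamma-\varphi_\gamma(0)$ and integrate over $\gamma$. The integrals converge absolutely, because $|\varphi_\gamma(s)-\varphi_\gamma(0)|\le C|s|$ for bounded $s$. We obtain
\begin{equation}\label{eq:balayage}
\int\bigl(\chi(y)-\chi(0)\bigr)\,d\mu_Z(y)\ge\sum_i\int_0^1\bigl(\chi(ty_i)-\chi(0)\bigr)\frac{1-t}t\,dt .
\end{equation}
Both sides depend only on the values of $\chi$ in the disc $|y|\le\|Z\|$. After multiplication by a cutoff function, \eqref{eq:balayage} therefore holds for every smooth subharmonic $\chi$.

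Let $\chi_\varepsilon$ be the convolution of $u$ with a standard mollifier of radius $\varepsilon\le1$. It is smooth and subharmonic, and it converges to $u$ pointwise. Since $|u(y)|\le C|y|^p$, the difference $|\chi_\varepsilon(y)-\chi_\varepsilon(0)|$ is at most $C\varepsilon^{p-1}|y|$ for $|y|\le\varepsilon$, and at most $C|y|^p$ for $|y|\ge\varepsilon$. On bounded sets it is thus at most $C|y|^{\min(1,p)}$, uniformly in $\varepsilon$. By dominated convergence, \eqref{eq:balayage} holds for $\chi=u$. The lemma follows, because $\int_0^1t^{p-1}(1-t)\,dt=1/(p(p+1))$.
\end{proof}

\subsection{Subharmonic envelopes}

The integrands we need are not subharmonic. We replace them by subharmonic minorants, using the iterated averaging of Edgar~\cite{Edgar}. For a $p$-integrand $\Psi$ put
\begin{equation}
(\mathsf R\Psi)(x,y)=\min_{0\le r\le1}\int_\T\Psi\bigl(x,(1+rw)y\bigr)\,dm(w).
\end{equation}
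This is again a $p$-integrand, and $\mathsf R\Psi\le\Psi$.

\begin{lemma}\label{lem:relax}
If $\Psi$ is valid, then so is $\mathsf R\Psi$.
\end{lemma}

\begin{proof}
Let $G$ be a polynomial and let $\rho$ be a real trigonometric polynomial. For large $n$ the function $(1+\rho(x)x^n)G(x)$ on $\T$ is a polynomial in $x$. Hence $\int_\T k(x,x^n)\,dm(x)\ge0$, where $k(x,w)=\Psi(x,(1+\rho(x)w)G(x))$.

The function $k$ is bounded, measurable in $x$, and continuous in $w$. For any such function, $\int k(x,x^n)\,dm\to\iint k\,dm\,dm$ as $n\to\infty$. Indeed, for the Fej\'er means $k_j$ of $k$ in the variable $w$ this is the Riemann--Lebesgue lemma, and $\int\sup_w|k-k_j|\,dm(x)\to0$ by dominated convergence. Therefore
\begin{equation}\label{eq:oscillation}
\iint\Psi\bigl(x,(1+\rho(x)w)G(x)\bigr)\,dm(w)\,dm(x)\ge0 .
\end{equation}

Every measurable $\rho\colon\T\to[0,1]$ is a bounded almost everywhere limit of real trigonometric polynomials, so~\eqref{eq:oscillation} holds for all such $\rho$. Let $\rho(x)$ be the least element of $\{0,\frac1l,\dots,1\}$ that minimizes the inner integral over this finite set. Letting $l\to\infty$, we get $\int(\mathsf R\Psi)(x,G(x))\,dm\ge0$.
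\end{proof}

\begin{proposition}\label{prop:envelope}
Let $\Psi$ be a valid $p$-integrand, and let $u=\lim_{k\to\infty}\mathsf R^k\Psi\le\Psi$. Then for almost every $x$ the function $u(x,\cdot)$ is continuous, subharmonic, and $p$-homogeneous on $\C$. Moreover, for every spectral curve,
\begin{equation}\label{eq:envelope}
\int_\T\sum_iu(x,y_i(x))\,dm(x)\ge0 .
\end{equation}
\end{proposition}

\begin{proof}
The sequence $\mathsf R^k\Psi$ decreases, so the limit exists in $[-\infty,\infty)$. Each term is valid by Lemma~\ref{lem:relax}. Theorem~\ref{thm:reduction} and monotone convergence give~\eqref{eq:envelope}. Applied to the trivial curve $y=1$, this shows that $u(x,1)>-\infty$ for almost every $x$. Fix such an $x$.

The function $u(x,\cdot)$ is upper semicontinuous and $p$-homogeneous, and it vanishes at $0$. By monotone convergence, $u(x,y)\le\int u(x,(1+rw)y)\,dm(w)$ for $0\le r\le1$. So it is subharmonic on $\C\setminus\{0\}$.

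Write $u(x,y)=|y|^ph(\arg y)$. Then $h$ is integrable and $h''+p^2h\ge0$ in the sense of distributions. Hence $h''$ is a finite measure, and $h$ agrees almost everywhere with a Lipschitz function. Two subharmonic functions that agree almost everywhere coincide, so $u(x,\cdot)$ is continuous on $\C\setminus\{0\}$. It is continuous at $0$ by homogeneity. A point is removable for a bounded subharmonic function, so $u(x,\cdot)$ is subharmonic on $\C$.
\end{proof}

\subsection{The transfer theorem}

\begin{theorem}\label{thm:transfer}
Let $0<p<\infty$, let $\gamma_1,\dots,\gamma_r\in L^\infty(\T;\C)$, and let $\epsilon_1,\dots,\epsilon_r\in\{\pm1\}$. Suppose that
\begin{equation}\label{eq:transfer}
\sum_{l=1}^r\epsilon_l\int_\T\bigl\|\Re\bigl(\gamma_l(x)F(x)\bigr)\bigr\|_p^p\,dm(x)\ge0
\end{equation}
for all scalar polynomials $F$. Then~\eqref{eq:transfer} holds for all square matrices $F$, of any size, with entries in the Hardy space $H^p(\D)$.
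\end{theorem}

\begin{proof}
Polynomials are dense in $H^p(\D)$, so we may assume that the entries of $F$ are polynomials. By assumption, the $p$-integrand $\Psi(x,y)=\sum_l\epsilon_l|\Re(\gamma_l(x)y)|^p$ is valid. Let $u$ be given by Proposition~\ref{prop:envelope}, and let $y_i(x)$ be the sheets of the spectral curve $\det(y-F(x))$. By~\eqref{eq:pencil} and Lemma~\ref{lem:Jensen}, for almost every $x\in\T$,
\begin{align*}
\sum_l\epsilon_l\bigl\|\Re\bigl(\gamma_l(x)F(x)\bigr)\bigr\|_p^p
&=p(p+1)\int\Psi(x,y)\,d\mu_{F(x)}(y)\\
&\ge p(p+1)\int u(x,y)\,d\mu_{F(x)}(y)\ \ge\ \sum_iu(x,y_i(x)).
\end{align*}
Integrate over $x$ and use~\eqref{eq:envelope}.
\end{proof}

\section{Weighted Hilbert transforms}\label{sec:Hilbert}

\subsection{Singular integral operators}

\begin{theorem}\label{thm:main}
Let $1<p<\infty$, let $a,b,c\in L^\infty(\R)$ be real, and let $Tf=cf+aH(bf)$. Then $T$ has the same norm on $L^p(\R;S_p)$ as on $L^p(\R)$.
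\end{theorem}

\begin{proof}
Let $C$ be the scalar norm. Functions with values in finite matrices are dense in $L^p(\R;S_p)$, and they include the scalar functions. So it is enough to prove that
\begin{equation}\label{eq:goal}
\int_\R\|Tf\|_p^p\,dt\le C^p\int_\R\|f\|_p^p\,dt
\end{equation}
for every $N\times N$ matrix $f$ with entries in $L^p(\R)$.

We make two reductions. First, $T$ commutes with complex conjugation. Replacing $f$ by $\bigl(\begin{smallmatrix}0&f\\f^*&0\end{smallmatrix}\bigr)$ therefore doubles both sides of~\eqref{eq:goal}, and we may assume that $f$ is Hermitian. Second, for a fixed $f$ both $Tf$ and $C$ depend continuously on $b\in L^\infty$. Setting $b$ equal to $\delta$ wherever $|b|<\delta$, and then letting $\delta\to0$, we may assume that $1/b$ is bounded.

For a Hermitian $f$ put $g=bf$ and $\Phi=g+iHg$. The matrices $g$ and $Hg$ are Hermitian, so
\begin{equation}\label{eq:real-parts}
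f=\Re\bigl(b^{-1}\Phi\bigr),\qquad Tf=\Re\bigl((cb^{-1}-ia)\Phi\bigr).
\end{equation}
By the theorem of M.~Riesz, the entries of $\Phi$ belong to the Hardy space $H^p$ of the upper half-plane. For $N=1$, every function of this space arises in this way from a real $f\in L^p(\R)$.

Put $x=(t-i)/(t+i)$, so that $dt=\pi|t+i|^2\,dm(x)$. The formula
\[
\Phi(t)=(t+i)^{-2/p}F(x)
\]
identifies the Hardy space of the half-plane with $H^p(\D)$. Let $\vartheta=(t+i)^{-2/p}|t+i|^{2/p}$, a function of modulus one, and regard
\[
\gamma_1=C\,b^{-1}\vartheta,\qquad\gamma_2=(cb^{-1}-ia)\,\vartheta
\]
as bounded functions of $x\in\T$. By~\eqref{eq:real-parts},
\begin{equation}
\int_\R\bigl(C^p\|f\|_p^p-\|Tf\|_p^p\bigr)\,dt=\pi\int_\T\bigl(\|\Re(\gamma_1F)\|_p^p-\|\Re(\gamma_2F)\|_p^p\bigr)\,dm .
\end{equation}
By the definition of $C$, this is nonnegative for all scalar $F\in H^p(\D)$. By Theorem~\ref{thm:transfer}, it is nonnegative for all matrices $F$.
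\end{proof}

\subsection{Arbitrary pairs of weights}

\begin{corollary}\label{cor:two-weight}
Let $1<p<\infty$, and let $v,w\colon\R\to[0,\infty)$ be measurable. Suppose that~\eqref{eq:two-weight-scalar} holds for all $g\in L^p(\R)$. Then
\begin{equation}
\int_\R\|Hg\|_p^p\,w\,dt\le C^p\int_\R\|g\|_p^p\,v\,dt\qquad\text{for all }g\in L^p(\R;S_p).
\end{equation}
\end{corollary}

\begin{proof}
Put $w_n=\min(w,n)$ and $v_n=v+1/n$. Inequality~\eqref{eq:two-weight-scalar} remains true for these weights. The functions $a=w_n^{1/p}$ and $b=v_n^{-1/p}$ are bounded, and $aHb$ has norm at most $C$ on $L^p(\R)$. We may assume that $\int\|g\|_p^p\,v\,dt$ is finite. Theorem~\ref{thm:main}, applied to $f=g/b$, gives
\[
\int_\R\|Hg\|_p^p\,w_n\,dt\le C^p\int_\R\|g\|_p^p\,v\,dt+\frac{C^p}n\int_\R\|g\|_p^p\,dt .
\]
Let $n\to\infty$.
\end{proof}

\begin{remark}
The proof uses no description of the admissible pairs $(v,w)$ and no information about the best constant. The Pichorides constant and the special subharmonic functions behind it play no role.
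\end{remark}

\begin{remark}
For $c=0$ the functions $a$ and $b$ in Theorem~\ref{thm:main} may be complex, since their phases do not affect either norm. For $c\ne0$ the argument needs real coefficients. In particular, it does not determine the completely bounded norm of the Riesz projection $\frac12(1+iH)$ between weighted spaces, and we leave this question open.
\end{remark}

\section{More examples}\label{sec:examples}

\subsection{Singular measures and Fuchsian Lax matrices}

\begin{corollary}\label{cor:measures}
Let $1<p<\infty$, and let $\sigma$ and $\omega$ be finite positive measures on $\R$ with disjoint compact supports. Then the Cauchy transform $f\mapsto\int f(s)(t-s)^{-1}d\sigma(s)$ has the same norm from $L^p(\sigma;S_p)$ to $L^p(\omega;S_p)$ as from $L^p(\sigma)$ to $L^p(\omega)$.
\end{corollary}

\begin{proof}
Denote either of the two norms by $\mathcal N(\sigma,\omega)$. Cut $\R$ into half-open intervals of a small length $\delta$. On each product of two intervals that has positive measure $\omega\times\sigma$, replace the kernel by its value at the center. The kernel changes uniformly by $O(\delta)$, and hence so does $\mathcal N$.

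The new operator factors through averaging over the intervals, which is a contraction. Its norm therefore depends only on the masses of the intervals. Let $\sigma_\delta$ and $\omega_\delta$ be the measures obtained by spreading these masses uniformly over the intervals. The same argument applies to them, so $\mathcal N(\sigma_\delta,\omega_\delta)=\mathcal N(\sigma,\omega)+O(\delta)$.

If $s_\delta$ and $w_\delta$ are their densities, then $\mathcal N(\sigma_\delta,\omega_\delta)$ is the corresponding norm of $\pi\,w_\delta^{1/p}Hs_\delta^{1-1/p}$. Apply Theorem~\ref{thm:main} and let $\delta\to0$.
\end{proof}

\begin{example}
Let $L(t)=\sum_kA_k/(t-s_k)$ be a Fuchsian Lax matrix with real poles, and let $t_j$ be finitely many other real points. Take positive numbers $v_k$ and $w_j$. By Corollary~\ref{cor:measures} for atomic measures, the inequality
\[
\sum_jw_j\|L(t_j)\|_p^p\le\sum_kv_k\|A_k\|_p^p
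\]
holds for residues $A_k$ of all sizes as soon as it holds for scalar residues, that is, for trivial spectral curves.
\end{example}

\subsection{The conjugate function on the circle}

Let $v,w\in L^\infty(\T)$ be nonnegative, and let $0<p<\infty$. For a Hermitian trigonometric polynomial $g$ with mean zero, the conjugate function $\tilde g$ is determined by $g+i\tilde g=xF(x)$, where $F$ is a polynomial and $\tilde g$ is Hermitian. Apply Theorem~\ref{thm:transfer} with $\gamma_1=x\,v^{1/p}$, $\gamma_2=-ix\,w^{1/p}$, and $(\epsilon_1,\epsilon_2)=(1,-1)$. We find that the inequality
\begin{equation}
\int_\T\|\tilde g\|_p^p\,w\,dm\le\int_\T\|g\|_p^p\,v\,dm
\end{equation}
holds for all Hermitian trigonometric polynomials with mean zero if it holds for the real scalar ones. The block matrix used in the proof of Theorem~\ref{thm:main} removes the assumption that $g$ is Hermitian.

\end{document}
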